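\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\sA}{\mathsf A}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sT}{\mathsf T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ai}{Ai}
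\DeclareMathOperator{\sgn}{sgn}

\title{\bf Curvature instability of thin vortex rings:\\ the sharp growth rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Formal and numerical work of Fukumoto and Hattori indicates that a thin vortex ring is destabilized by its own curvature, with maximal growth rate $\frac{165}{256}\e$, where $\e$ is the ratio of the core radius to the ring radius. We prove this for the exact steady rings of the 3d Euler equations with uniform potential vorticity. Every sufficiently thin ring has non-axisymmetric eigenvalues with real part $\frac{165}{256}\e+o(\e)$, and their number tends to infinity as $\e\to0$. Conversely, no non-axisymmetric solution of the linearized equations with vorticity confined to the core grows faster. The eigenvalues come from a Kato reduction to a $2\times2$ Hamiltonian matrix, at collisions of Kelvin waves concentrated near the edge of the core. The upper bound follows from a block-decoupling of all collisions at once and from a sharp inequality for the resonant blocks.
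\end{abstract}

\tableofcontents

\section{Introduction and main results}

The stability of vortex rings is among the oldest questions on the Euler equations. The basic example, going back to Helmholtz and Kelvin, is the thin ring whose vorticity is proportional, inside the core, to the distance from the symmetry axis. Such rings were constructed by Fraenkel \cite{Fr1,Fr2}. Cao, Qin, Yu, Zhan and Zou \cite{CQYZZ} proved their uniqueness and their orbital stability under axisymmetric perturbations without swirl.

Laboratory rings, however, develop waves along their circumference \cite{WS}. The core of a thin ring resembles a Rankine vortex, whose oscillations were computed by Kelvin \cite{Kel}, and the instability is attributed to resonances between two such oscillations. Let $\e$ be the ratio of the core radius to the ring radius, and let the core rotate with unit angular velocity. Widnall and Tsai \cite{WT} found formally that the strain which the ring induces on itself gives growth rates of order $\e^2\log(1/\e)$. Much later, Hattori and Fukumoto \cite{HF,FH} discovered a stronger mechanism, of order $\e$, which they named \emph{curvature instability}. It couples Kelvin waves with angular wavenumbers $m$ and $m+1$. Their expansions and numerical computations indicate that the supremum of the growth rates, over infinitely many resonances, is $\frac{165}{256}\e$ and is approached as $m\to\infty$.

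We know of no proof of this prediction. Geometric optics \cite{FV,LH} turns short-wave computations like those of \cite{HF} into lower bounds for the norm of the linearized flow. It produces neither eigenvalues nor upper bounds for that norm.

\smallskip
This paper proves both halves of the prediction.
\begin{itemize}
\item \emph{Instability:} every sufficiently thin ring has many eigenvalues with real part $\frac{165}{256}\e+o(\e)$.
\item \emph{Optimality:} no non-axisymmetric perturbation of the core grows faster, whatever its wavelength and frequency.
\end{itemize}
We use the strategy devised by Berti, Maspero and Ventura \cite{BMV1,BMV} for the Benjamin--Feir instability of Stokes waves. There, Kato's theory reduces a cluster of eigenvalues to a small Hamiltonian matrix, which is then rescaled and block-decoupled. The main new difficulty is that the upper bound involves infinitely many clusters, which are not uniformly separated from each other.

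\subsection*{Curvature instability of Kelvin's ring}

Let $U=U_\e$ be the velocity field of a thin ring in the frame that moves with it, see Definition \ref{def:ring}. The linearized Euler equations on the space $L^2_\sigma$ of square integrable divergence-free fields on $\R^3$ are
\begin{equation}\label{lin}
\pa_tv=\cL_\e v,\qquad \cL_\e v:=-\mathbb P\,(U\cdot\nabla v+v\cdot\nabla U),
\end{equation}
where $\mathbb P$ is the Leray projector. For an integer $n\ne0$, let $\cX_n$ be the space of complex fields in $L^2_\sigma$ that have azimuthal wavenumber $n$ and are irrotational outside the closed core. These spaces are mutually orthogonal and invariant under \eqref{lin}. Throughout the paper
\[
\Lambda:=\frac{165}{256}.
\]

\begin{teo}\label{thm:main}{\bf (Sharp growth rate)}
Consider a family of thin rings. For any $\delta>0$ and $N\in\mathbb N$ there are $\e_0,C_\delta>0$ such that every ring of the family with $\e<\e_0$ has the following properties.
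\begin{itemize}
\item[(i)] There are $N$ consecutive integers $n\geq1$ for each of which $\cL_\e|_{\cX_n}$ has an isolated eigenvalue $\lambda$ with $\re\lambda\ge(\Lambda-\delta)\e$.
\item[(ii)] For all $n\ne0$, $v\in\cX_n$ and $t\ge0$,
\[
\|e^{t\cL_\e}v\|_{L^2}\le C_\delta\, e^{(\Lambda+\delta)\e t}\,\|v\|_{L^2}.
\]
\end{itemize}
In particular, on $\bigoplus_{n\neq0}\cX_n$, the supremum of the real parts of the eigenvalues of $\cL_\e$ and the growth bound of $e^{t\cL_\e}$ are both equal to $\Lambda\e+o(\e)$.
\end{teo}

Some remarks on the statement follow.
\\[1mm]\indent
1. {\sc Physical units.} For a ring of radius $R$, core radius $a$ and circulation $\Gamma$, the maximal growth rate is asymptotic to $\frac{165}{256}\frac{\Gamma}{2\pi aR}$ as $a/R\to0$.
\\[1mm]\indent
2. {\sc No exceptional rings.} The wavenumber along the core is confined to the lattice $\e\mathbb Z$, and each unstable band has width of order $\e$. A given band may therefore miss the lattice. The bands of Theorem \ref{thm:eig} contain as many lattice points as we wish once $m$ is large. This is why (i) holds for every small $\e$.
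\\[1mm]\indent
3. {\sc Relation with Fukumoto--Hattori.} The mechanism, the value of $\Lambda$ and the sequence of resonances that approaches it are due to \cite{HF,FH}. What we add is the existence of the eigenvalues for the exact ring, the inequality showing that no other resonance does better (Lemma \ref{lem:res}), and a bound on the evolution that is uniform in all wavenumbers.
\\[1mm]\indent
4. {\sc The class of perturbations.} The spaces $\cX_n$ contain the non-axisymmetric perturbations $\mathbb P(\xi\times\curl U)$ obtained by displacing the vortex lines, including those that deform the boundary of the core. Part (ii) makes no claim about vorticity placed in the surrounding potential flow. We do not treat the nonlinear dynamics.
\\[2mm]
{\it Further literature.} The instability of a strained straight vortex was derived formally in \cite{MS}, and the curvature instability of Gaussian cores in \cite{BL}. For straight columns, Gallay and Smets \cite{GS} proved spectral stability for a class of smooth profiles, and Albritton and O\.za\'nski \cite{AO} proved instability for columns with axial flow. The unstable ring of Albritton, Bru\'e and Colombo \cite{ABC} inherits an axisymmetric instability from an unstable planar vortex. Guo, Jeong and Zhao \cite{GJZ} recently proved linear-in-time axisymmetric filamentation near thin rings.

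\section{The linearized Euler equations at a thin ring}

In this section we reduce \eqref{lin} to the core and state Theorem \ref{thm:eig}, which describes the unstable eigenvalues.
\\[1mm]
{\bf Thin vortex rings.} Let $\e^{-1}+x$ be the distance from the symmetry axis, $y$ the coordinate along the axis and $\e z$ the azimuthal angle, with $(x,y,z)$ positively oriented. The Euclidean metric is $dx^2+dy^2+h^2dz^2$, where $h:=1+\e x$. We write $X=(x,y)=(r\cos\theta,r\sin\theta)$, $B_R:=\{r<R\}$ and $B:=B_1$.

An axisymmetric field $U=h^{-1}(\psi_y\,\pa_x-\psi_x\,\pa_y)$ has vorticity $2\one_D\,\pa_z$ if $-\dv(h^{-1}\nabla\psi)=2h\one_D$. If $U$ is a uniform stream at infinity, the Biot--Savart law reads (see \cite{FS})
\begin{equation}\label{psi}
\psi(X)=\frac1\pi\int_D h^{1/2}h'^{\,3/2}\,\Theta\Big(\frac{\e^2|X-X'|^2}{hh'}\Big)dX'-\frac{Wh^2}{2\e}-W_0,\qquad
\Theta(s):=\int_0^\pi\frac{\cos t\,dt}{\sqrt{2-2\cos t+s}},
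\end{equation}
where $h':=1+\e x'$ and $W,W_0$ are constants.

\begin{defn}\label{def:ring}{\bf (Thin rings)}
A \emph{family of thin rings} is a family of open sets $D_\e$, with $\e>0$ accumulating at $0$, such that:
\begin{itemize}
\item[(a)] $D_\e$ has area $\pi$ and centroid $0$, and $B_{1-o(1)}\subset D_\e\subset B_{1+o(1)}$ as $\e\to0$;
\item[(b)] for some $W,W_0$ depending on $\e$, the function \eqref{psi} with $D=D_\e$ vanishes on $\pa D_\e$.
\end{itemize}
\end{defn}

Condition (b) says that $U$ is a steady Euler flow. The conditions on area and centroid only fix the origin, the unit of length and the value of $\e$. Steady rings with uniform potential vorticity, whose cross-sections are arbitrarily small and asymptotically circular, exist by \cite{Fr1,Fr2}; see also \cite[Theorem 1.1 and Appendix B]{CQYZZ}. We use nothing about them beyond (a) and (b). The next lemma is proved in Appendix \ref{app}.

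\begin{lem}\label{lem:Phi}{\bf (Straightening of the core)}
For small $\e$ the field $U$ is bounded and Lipschitz. There is a $C^1$ diffeomorphism $\Phi$ of $\R^2$, equal to the identity for $r\geq2$, that maps $\overline B$ smoothly onto $\overline{D_\e}$ and has the following properties.
\begin{itemize}
\item[(i)] $\Phi=\mathrm{id}+\e\Phi_1+O(\e^{3/2})$ in $C^1$, where $\Phi_1$ does not depend on $\e$ and
\begin{equation}\label{Phi1}
\Phi_1=\big(\tfrac18(5-5x^2-7y^2),\ \tfrac14xy\big)\quad\text{in }B.
\end{equation}
In particular $\Phi_1=\frac14\sin\theta\,\pa_\theta$ on $\pa B$.
\item[(ii)] In the coordinates $(X,z)\mapsto(\Phi(X),z)$, for $X\in B$, the volume form is $dx\,dy\,dz$ and
\[
U=\Omega(r)\,\pa_\theta,\qquad \curl U=2\,\pa_z,\qquad \|\Omega-1\|_{C^1}=O(\e^{3/2}).
\]
\end{itemize}
\end{lem}

From now on we work in these coordinates.
\\[1mm]
{\bf Linearization at the ring.} Since $U$ is bounded, Lipschitz and divergence-free, $\mathbb P\,U\cdot\nabla$ is skew-adjoint on $L^2_\sigma$, and $\cL_\e$ generates a group. Let $\mathcal T(t)$ be the push-forward of vector fields by the flow of $U$. It is a group on $L^2_\sigma$ with generator $w\mapsto w\cdot\nabla U-U\cdot\nabla w$. From $(w\cdot\nabla U)\cdot v-(v\cdot\nabla U)\cdot w=(v\times\curl U)\cdot w$ we see that $v(t)=e^{t\cL_\e}v(0)$ satisfies
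\begin{equation}\label{weak}
\frac d{dt}\big(v(t),\mathcal T(t)w\big)_{L^2}=\big(v(t)\times\curl U,\mathcal T(t)w\big)_{L^2}\qquad\text{for all }w\in L^2_\sigma .
\end{equation}
By complex conjugation it is enough to consider $n\geq1$. Fields of wavenumber $n$ depend on $z$ through $e^{ikz}$, with
\[
k:=n\e\geq\e .
\]
Where such a field is irrotational, it is the gradient of $(v\cdot\pa_z)/(ik)$. Hence it lies in $\cX_n$ if and only if it is orthogonal to all $w\in L^2_\sigma$ that vanish in the core. By \eqref{weak}, $\cX_n$ is invariant. Moreover each $v\in\cX_n$ is the divergence-free extension of least energy of its restriction to the core.
\\[1mm]
{\bf Reduction to the core.} We describe a field by its contravariant components multiplied by the volume density, and we drop the factor $e^{ikz}$. Put $\nabla_k:=(\pa_x,\pa_y,ik)$. A field $V=(V_1,V_2,V_3)$ is then divergence-free if $\nabla_k\cdot V=0$. Up to the factor $2\pi/\e$, its squared $L^2$ norm is $\int_{h>0}\fg V\cdot\overline V\,dX$, where
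\begin{equation}\label{metric}
\fg:=\frac1{(h\circ\Phi)\det D\Phi}\begin{pmatrix}D\Phi^{\top}D\Phi&0\\0&(h\circ\Phi)^2\end{pmatrix}.
\end{equation}
The analogue of $\cX_n$ for the straight vortex is
\[
E_k:=\big\{v\in L^2(\R^2;\C^3):\ \nabla_k\cdot v=0,\ \ v=\nabla_k\phi\text{ in }\{r>1\}\text{ for some }\phi\big\},
\]
with the scalar product $(\cdot,\cdot)$ and norm $\|\cdot\|$ of $L^2(\R^2)$. Every divergence-free field in $L^2(B)$ has exactly one extension in $E_k$ and exactly one in $\cX_n$. We use this to identify $\cX_n$ with $E_k$. The scalar product of $\cX_n$ becomes $(\sG v,w)$, where
\begin{equation}\label{G}
(\sG v,v)=\min\Big\{\int_{h>0}\fg V\cdot\overline V\,dX:\ V\text{ divergence-free},\ V=v\text{ in }B\Big\}.
\end{equation}
By Proposition \ref{prop:G} below, $\sG=I+O(\e)$ uniformly in $n$.

We use the components $v_\pm:=(v_1\pm iv_2)/\sqrt2$ and $v_3$, and we set $\pa_\pm:=(\pa_x\pm i\pa_y)/\sqrt2$. The space $E_k$ is the orthogonal sum of the sectors $E_{k,m}$, $m\in\mathbb Z$, in which $v_\pm\propto e^{i(m\pm1)\theta}$ and $v_3\propto e^{im\theta}$. Let $\sM$ be the self-adjoint operator equal to $m$ on $E_{k,m}$. Define a self-adjoint operator $\sA$ on $E_k$ by
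\begin{equation}\label{A}
(\sA v,w):=2\int_B(v_+\overline{w_+}-v_-\overline{w_-})\,dX=2i\int_B(v_2\overline{w_1}-v_1\overline{w_2})\,dX .
\end{equation}
It preserves the sectors, $\|\sA\|\le2$, and in the components $(+,-,3)$
\begin{equation}\label{Aq}
\sA v=\one_B\,(2v_+,-2v_-,0)+\nabla_kq\qquad\text{for some }q\in H^1(\R^2).
\end{equation}
Let $\sT(t)=e^{-it\sD}$ be the group on $E_k$ that acts in $B$ as the push-forward by $(r,\theta)\mapsto(r,\theta+\Omega(r)t)$. Outside $B$ it acts as the rotation by the angle $\Omega(1)t$. For $v\in E_{k,m}$ we have $\sD v=m\Omega v+i\Omega'v_r\pa_\theta$ in $B$, and $\sD v=m\Omega(1)v$ outside. Since the flow preserves area,
\begin{equation}\label{DT}
\|(\sD-m)|_{E_{k,m}}\|\le C(1+|m|)\e^{3/2},\qquad \sT(t)^*\sA\sT(t)=\sA .
\end{equation}
For $v\in\cX_n$, both sides of \eqref{weak} depend only on the restriction of $w$ to the core. Thus \eqref{weak} reads $\frac d{dt}(\sG v,\sT(t)w)=-i(\sA v,\sT(t)w)$. In terms of $u:=\sG v$ this is
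\begin{equation}\label{evol}
\frac d{dt}\big(\sT(t)^*u\big)=-i\,\sT(t)^*\sA\sG^{-1}u .
\end{equation}
Consequently $\cL_\e|_{\cX_n}$ is similar to $-i\sH$, where
\begin{equation}\label{H}
\sH:=\sD^*+\sA\sG^{-1}.
\end{equation}
{\bf The spectrum of the straight vortex.} For $\e=0$ and fixed $k>0$, \eqref{H} becomes the self-adjoint operator $\sH_0:=\sM+\sA$. Let $J_m,K_m$ be the Bessel functions and $j_m$ the first positive zero of $J_m$. Set
\[
\kappa_m=\kappa_m(k):=-\frac{kK_m'(k)}{K_m(k)}=\min_{f(1)=1}\int_1^\infty\Big(|f'|^2+\Big(\frac{m^2}{r^2}+k^2\Big)|f|^2\Big)r\,dr .
\]
For $v\in E_{k,m}$ the exterior potential $\phi$ is a multiple of $K_m(kr)e^{im\theta}$. Hence
\begin{equation}\label{ext}
v_r=-\kappa_m\phi\ \text{ on }\pa B,\qquad \|v\|^2_{\rm out}:=\int_{r>1}|v|^2=2\pi\kappa_m\,|\phi|^2_{r=1}.
\end{equation}
By the variational formula, $\kappa_m=\kappa_{-m}$ increases with $|m|$ and with $k$, while $\kappa_m/k^2$ decreases with $k$. The recurrence relations and Lommel's integral give
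\begin{equation}\label{Kid}
\frac{K_{m+1}(k)}{K_m(k)}=\frac{\kappa_m+m}k=\frac k{\kappa_{m+1}-m-1},\qquad
2\int_k^\infty sK_m(s)^2ds=(\kappa_m^2-m^2-k^2)K_m(k)^2 .
\end{equation}
The second identity shows that $k^2<\kappa_m^2-m^2$. The first then gives $\kappa_{m+1}-m-1<\kappa_m-m$. Therefore
\begin{equation}\label{kappa}
\kappa_m\ge\sqrt{m^2+k^2},\qquad \kappa_m\le\kappa_{m+1}\le\kappa_m+1\quad(m\geq0),\qquad \kappa_1=1+k^2/\kappa_0\le1+k .
\end{equation}
Write $\sA_m:=\sA|_{E_{k,m}}$. Part (ii) of the next lemma is Kelvin's dispersion relation \cite{Kel}.

\begin{lem}\label{lem:kelvin}{\bf (Kelvin waves)}
\begin{itemize}
\item[(i)] $\sA_m$ is compact. If $\sigma(k)$ is its $j$-th largest positive, or $j$-th smallest negative, eigenvalue, then
$|\sigma(k)|\le|\sigma(k')|\le(k'/k)^2|\sigma(k)|$ for $k<k'$.
\item[(ii)] A number $\sigma$ with $0<|\sigma|<2$ is an eigenvalue of $\sA_m$ if and only if $J_m(\eta)\neq0$ and
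\begin{equation}\label{disp}
\frac{\eta J_m'(\eta)}{J_m(\eta)}=\frac{2m}\sigma+\frac{4-\sigma^2}{\sigma^2}\,\kappa_m,\qquad\text{where}\quad \eta:=\frac{k\sqrt{4-\sigma^2}}{|\sigma|}.
\end{equation}
It is simple. An eigenvector has exterior potential equal to $J_m(\eta)e^{im\theta}$ on $\pa B$, and in $B$ it is
\begin{equation}\label{mode}
v_\pm=k\sgn(\sigma)\sqrt{\frac{2\pm\sigma}{2(2\mp\sigma)}}\;J_{m\pm1}(\eta r)e^{i(m\pm1)\theta},\qquad v_3=ikJ_m(\eta r)e^{im\theta}.
\end{equation}
\item[(iii)] $\|\sA_0\|\le\frac56k$.
\end{itemize}
\end{lem}

\begin{proof}
(i) In $B$ write $(v_1,v_2)=\nabla g+\nabla^\perp g_0+\nabla^\perp g_1$. Here $g\in H^2\cap H^1_0$ solves $\Delta g=-ikv_3$, $g_0\in H_0^1$, and $g_1$ is harmonic. On a fixed sector, $v\mapsto\nabla g$ is compact and $v\mapsto\nabla^\perp g_1$ has rank at most one. The form \eqref{A} vanishes on pairs of fields of the type $\nabla^\perp g_0$. Hence $\sA_m$ is compact.

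Now parametrize $E_{k,m}$ by $v'=(v_1,v_2)|_B$. The form \eqref{A} does not depend on $k$, and
\[
\|v\|^2=\int_B\big(|v'|^2+k^{-2}|\dv v'|^2\big)+2\pi\kappa_m^{-1}|v_r|^2_{r=1}.
\]
This quantity decreases with $k$, and its product with $k^2$ increases. The min-max principle gives the inequalities.

(ii) By \eqref{Aq}, $\sA v=\sigma v$ means that, for some $\phi\in H^1(\R^2)$, we have $v=\nabla_k\phi$ outside $B$ and
\[
v_\pm=\frac{\sigma}{\sigma\mp2}\,\pa_\pm\phi,\qquad v_3=ik\phi\qquad\text{in }B .
\]
In $B$ the equation $\nabla_k\cdot v=0$ becomes $\Delta\phi+\eta^2\phi=0$. So $\phi=J_m(\eta r)e^{im\theta}$ up to a factor, which gives \eqref{mode}. The inner trace of $v_r$ is $\sigma(\sigma\phi_r-2m\phi)/(\sigma^2-4)$. It equals the outer trace $-\kappa_m\phi$ exactly when \eqref{disp} holds.

(iii) For $m=0$ the radial part of $v$ is $\nabla g$. Thus $\|v_r\|_{L^2(B)}\le j_0^{-1}\|\Delta g\|_{L^2(B)}=kj_0^{-1}\|v_3\|_{L^2(B)}$. Hence $|(\sA v,v)|\le4\|v_r\|_{L^2(B)}\|v_\theta\|_{L^2(B)}\le 2kj_0^{-1}\|v\|^2$, and $j_0>2.4$.
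\end{proof}

We can now describe the unstable eigenvalues.

\begin{teo}\label{thm:eig}{\bf (Unstable eigenvalues)}
For every large integer $m$ there are a number $k_m$ and real functions $\omega_m,d_m,\gamma_m$ on $[k_m-1,k_m+1]$ with $|d_m(k)|\le4|k-k_m|/m$ and, uniformly as $m\to\infty$,
\[
k_m/m\to1/\sqrt{15},\qquad \omega_m-m\to\tfrac12,\qquad \gamma_m\to\Lambda ,
\]
such that the following holds. Fix $m$ and $N$. If $\e$ is small enough and $k=n\e$ satisfies $|k-k_m|\le N\e$, then $\cL_\e|_{\cX_n}$ has two isolated eigenvalues, counted with multiplicity, of the form
\begin{equation}\label{lambda}
\lambda^\pm=-i\,\omega_m(k)\pm\sqrt{\e^2\gamma_m(k)^2-d_m(k)^2}+O(\e^{5/4}).
\end{equation}
The constant in the remainder depends on $m$ and $N$.
\end{teo}

\noindent{\bf Ideas and plan of the proof.} In the coordinates of Lemma \ref{lem:Phi} the vorticity and the volume form of the core are exactly those of the straight vortex. To first order, the curvature enters only through the kinetic energy $\sG$. The proof has three steps.
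\\[1mm]\indent
1. \emph{Expansion of the energy (Section \ref{sec:G}).} We show that $\sG=I+\e(\sC+\sC^*)+O(\e^{3/2})$, where $\sC$ raises $m$ by one. The remainder is uniform in $n$, down to wavelengths comparable with the whole ring.
\\[1mm]\indent
2. \emph{Kato reduction (Section \ref{sec:kato}).} Eigenvalues $\sigma_1$ of $\sA_m$ and $\sigma_2$ of $\sA_{m+1}$ give a double eigenvalue of $\sH_0$ when $\sigma_1-\sigma_2=1$. As in \cite{BMV}, we represent the perturbed operator on the corresponding spectral subspace by a small matrix. The Krein signatures are the signs of $\sigma_1,\sigma_2$. If they differ, the growth rate is $\e|\sigma_1\sigma_2|^{1/2}|(\sC f_1,f_2)|$, where $f_1,f_2$ are the unit eigenvectors. For waves concentrated at the edge of the core, the coefficient of $\e$ tends to $\Lambda$.
\\[1mm]\indent
3. \emph{Rescaling and block-decoupling (Section \ref{sec:block}).} We rescale by a regularization of the singular weight $|\sA|^{-1/2}$, which makes couplings of equal signature harmless. Averaging in time then removes the non-resonant blocks, with no need for spectral gaps. Two quadratic identities bound every remaining block by $\Lambda$.

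\section{Expansion of the kinetic energy}\label{sec:G}

All constants in this section are independent of $k\ge\e$ and of $m$. We write $Z:=x+iy$.

\begin{prop}\label{prop:G}
There is an operator $\sC$ on $E_k$, bounded uniformly in $k$ and mapping $E_{k,m}$ into $E_{k,m+1}$, such that
\begin{equation}\label{Gexp}
\sG=I+\e(\sC+\sC^*)+O(\e^{3/2}).
\end{equation}
For $u\in E_{k,m}$ and $v\in E_{k,m+1}$ we have $(\sC u,v)=c_{\rm in}(u,v)+c_{\rm out}(u,v)$, where
\begin{align}
c_{\rm in}(u,v)&=\int_B\Big[Z\big(u_3\overline{v_3}-\tfrac12u_+\overline{v_+}-\tfrac12u_-\overline{v_-}\big)-\tfrac32\overline Z\,u_+\overline{v_-}\Big]dX,\label{cin}\\
|c_{\rm out}(u,v)|&\le\frac12\Big(1+\frac1{\min(\kappa_m,\kappa_{m+1})}\Big)^{1/2}\|u\|_{\rm out}\|v\|_{\rm out}.\label{cout}
\end{align}
Moreover, for $t$ in any fixed bounded interval,
\begin{equation}\label{Gt}
\sT(t)^*\sT(t)=I+O(\e^{3/2}),\qquad \sT(t)^*\sG\sT(t)=I+\e(e^{it}\sC+e^{-it}\sC^*)+O(\e^{3/2}).
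\end{equation}
\end{prop}

The perturbation of the metric grows with $r$, so we first need a decay estimate.

\begin{lem}\label{lem:weight}
Every $v\in E_k$ satisfies $\int_{\R^2}(1+r)^{3/2}|v|^2\le C\|v\|^2$.
\end{lem}

\begin{proof}
The weight is radial, so we may assume $v\in E_{k,m}$. Let $e(R):=\int_{r>R}|v|^2=2\pi R\,|\phi\,\phi_r|_{r=R}$ for $R\ge1$. Then
\[
-e'(R)=2\pi R\big(|\phi_r|^2+(m^2R^{-2}+k^2)|\phi|^2\big)\ge2\sqrt{m^2R^{-2}+k^2}\;e(R).
\]
If $m\neq0$ we get $e(R)\le R^{-2}e(1)$, which is enough. If $m=0$ we get $e(R)\le \exp(-2k(R-1))\,e(1)$, so the weighted exterior integral is at most $C(1+k^{-3/2})e(1)$. This settles the case $k\geq1$.

For $m=0$ and $k<1$ we use $2\pi v_r|_{r=1}=-ik\int_Bv_3$. Together with \eqref{ext} it gives
$e(1)\le k^2\|v\|^2/(2\kappa_0)\le Ck^2\log(2/k)\|v\|^2$, which compensates the factor $k^{-3/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:G}]
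{\bf The first order term.} By \eqref{metric} and Lemma \ref{lem:Phi}, for $r\le1/(2\e)$,
\[
\fg^{\pm1}=I\pm\e\fg_1+O\big(\e^{3/2}(1+r)^{3/2}\big),\qquad
\fg_1:=\begin{pmatrix}D\Phi_1+D\Phi_1^\top&0\\0&2x\end{pmatrix}-(x+\dv\Phi_1)I ,
\]
and $|\fg_1|\le C(1+r)$ on $\R^2$. Let $\chi$ be a cutoff equal to $1$ for $r\le1/(4\e)$ and to $0$ for $r\ge1/(2\e)$, with $|\nabla\chi|\le C\e$. Given $v\in E_k$, define two fields that equal $v$ in $B$, and outside $B$ are
\[
V:=\big(\chi\nabla\phi,\ ik^{-1}\dv(\chi\nabla\phi)\big),\qquad Y:=\nabla_k(\chi\phi).
\]
Both equal $v$ for $r\le1/(4\e)$. Both are bounded pointwise by $C|v|$, because $\e\le k$. The field $V$ is admissible in \eqref{G}. If $V_*$ is the minimizer, integration by parts gives $\int V_*\cdot\overline Y=\|v\|^2$, since $V_*$ and $v$ have the same flux through $\pa B$. Hence
\[
2\|v\|^2-\int\fg^{-1}Y\cdot\overline Y\le(\sG v,v)\le\int\fg V\cdot\overline V .
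\]
By Lemma \ref{lem:weight}, both bounds equal $\|v\|^2+\e\int_{\R^2}\fg_1v\cdot\overline v+O(\e^{3/2})\|v\|^2$. By the same lemma, the interior and exterior parts of the form $\int\fg_1u\cdot\overline v$ are bounded uniformly in $k$. It remains to compute them.
\\[1mm]
{\bf The interior part.} By \eqref{Phi1}, in $B$ we have $\dv\Phi_1=-x$ and
\[
\fg_1=\begin{pmatrix}-\frac52x&-\frac32y&0\\-\frac32y&\frac12x&0\\0&0&2x\end{pmatrix},\qquad
\fg_1u\cdot\overline v=x\big(2u_3\overline{v_3}-u_+\overline{v_+}-u_-\overline{v_-}\big)-\tfrac32\big(Zu_-\overline{v_+}+\overline Zu_+\overline{v_-}\big).
\]
After integration in $\theta$ only adjacent sectors interact, and we obtain \eqref{cin}.
\\[1mm]
{\bf The exterior part.} Let $\phi,\varphi$ be the potentials of $u,v$, each in a single sector. They solve $\Delta\phi=k^2\phi$ and $\Delta\varphi=k^2\varphi$. The terms of $\fg_1u\cdot\overline v$ that contain $\Phi_1$ are therefore the divergence of
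$(\Phi_1\cdot\nabla\phi)\nabla\overline\varphi+(\Phi_1\cdot\nabla\overline\varphi)\nabla\phi-(u\cdot\overline v)\Phi_1$. Thus
\begin{equation}\label{outer}
\int_{r>1}\fg_1u\cdot\overline v=-\frac14\int_{\pa B}\sin\theta\,(\phi_\theta\overline{\varphi_r}+\phi_r\overline{\varphi_\theta})\,d\theta-\int_{r>1}x\,(\nabla\phi\cdot\nabla\overline\varphi-k^2\phi\overline\varphi).
\end{equation}
Again only adjacent sectors interact. We let $\sC$ be the part of the form $\int\fg_1u\cdot\overline v$ that raises $m$, and \eqref{Gexp} follows.

Take $\phi=K_m(kr)e^{im\theta}/K_m(k)$ and $\varphi=K_{m+1}(kr)e^{i(m+1)\theta}/K_{m+1}(k)$. Write $\kappa=\kappa_m$ and $\kappa'=\kappa_{m+1}$. The boundary term in \eqref{outer} equals $\frac\pi4(m\kappa'-(m+1)\kappa)$. The recurrence relations give
\[
\nabla\phi\cdot\nabla\overline\varphi-k^2\phi\overline\varphi=\frac kr\,\frac{(m+1)K_{m+1}(kr)^2-mK_m(kr)^2}{K_m(k)K_{m+1}(k)}\,e^{-i\theta}.
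\]
By \eqref{Kid}, the last term of \eqref{outer}, with its sign, equals $-\frac\pi2\big((2m+1)(\kappa'-\kappa)+1\big)$. Altogether
\[
c_{\rm out}(u,v)=-\tfrac\pi4\big((3m+2)\kappa'-(3m+1)\kappa+2\big).
\]
This expression is invariant under $m\mapsto-m-1$, so we may assume $m\ge0$. By \eqref{kappa}, the bracket is positive and at most $\kappa'+3(m+1)\le4\kappa'$. Since $\|u\|_{\rm out}\|v\|_{\rm out}=2\pi\sqrt{\kappa\kappa'}$ and $\kappa'\le\kappa+1$, we get \eqref{cout}.
\\[1mm]
{\bf Proof of \eqref{Gt}.} In the integrals over $B$ we change variables by the flow of $U$. This flow preserves area and is $O(\e^{3/2})$-close in $C^1$ to the rotation by the angle $t$. So the pull-backs of the tensors $I$ and $\fg_1$ by these two maps differ uniformly by $O(\e^{3/2})$. The rotation fixes $I$ and multiplies $c_{\rm in}$ by $e^{it}$. Outside $B$, $\sT(t)$ preserves $\|\cdot\|_{\rm out}$ and multiplies $c_{\rm out}$ by $e^{i\Omega(1)t}=e^{it}+O(\e^{3/2})$. Now apply \eqref{Gexp}.
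\end{proof}

\section{Matrix representation at a collision of Kelvin waves}\label{sec:kato}

In this section we prove Theorem \ref{thm:eig}. We use the following classical asymptotics \cite[\S\S10.19--10.21]{DLMF}. As $l\to\infty$, locally uniformly in $t\in\R$,
\begin{equation}\label{airy}
\begin{gathered}
(l/2)^{1/3}J_l(l+tl^{1/3})\to\Ai(-2^{1/3}t),\qquad (l/2)^{2/3}J_l'(l+tl^{1/3})\to-\Ai'(-2^{1/3}t),\\
j_l=l-2^{-1/3}\mathrm a\,l^{1/3}+o(1),
\end{gathered}
\end{equation}
where $\mathrm a<0$ is the first zero of $\Ai$. Recall also that, for $l\geq1$, the quotient $\eta J_l'(\eta)/J_l(\eta)$ is less than $l$ on $(0,j_l)$ and positive on $(0,l)$, and that $j_l>l$.

\begin{lem}\label{lem:coll}{\bf (Collisions)}
For large $m$ and $k\in[0.25m,0.27m]$ there are eigenvalues $\sigma_1(k)>0$ of $\sA_m$ and $\sigma_2(k)<0$ of $\sA_{m+1}$ with the following properties.
\begin{itemize}
\item[(i)] They are $(4/m)$-Lipschitz in $k$. The corresponding numbers $\eta$ in \eqref{disp} are $j_m+o(m^{1/3})$, uniformly in $k$.
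\item[(ii)] $\sigma_1-\sigma_2=1$ at some $k_m=(1+o(1))m/\sqrt{15}$.
\item[(iii)] At $k=k_m$, the number $\omega_*:=m+\sigma_1$ is an isolated eigenvalue of $\sH_0$ of multiplicity exactly two.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $l\in\{m,m+1\}$ and $0<|\sigma|\le\frac23$. Since $\kappa_l\ge l$, the right side of \eqref{disp} with index $l$ is at least $l(4-\sigma^2-2|\sigma|)/\sigma^2\ge5l$. So every eigenvalue in this range has $\eta>j_l$, and therefore
\begin{equation}\label{small}
|\sigma|=\frac{2k}{\sqrt{k^2+\eta^2}}<\frac{2k}m\le0.54 .
\end{equation}
Fix a small $t>0$. As $\eta$ runs over $(j_l,j_l+tm^{1/3}]$, the left side of \eqref{disp} passes continuously from $+\infty$ to a value $O(m^{2/3})$, by \eqref{airy}. For large $m$, this interval thus contains a solution for each sign of $\sigma$.

Let $\sigma_1$ be the largest eigenvalue of $\sA_m$ in $(0,\frac23]$, and $\sigma_2$ the smallest eigenvalue of $\sA_{m+1}$ in $[-\frac23,0)$. They correspond to the smallest solutions $\eta>j_l$. Since $t$ is arbitrary, $\eta=j_m+o(m^{1/3})$. By \eqref{small}, no eigenvalue crosses $\pm\frac23$ as $k$ varies. Hence $\sigma_1,\sigma_2$ keep their positions in the ordered lists of eigenvalues. Lemma \ref{lem:kelvin}(i) gives the Lipschitz constant $\sup 2|\sigma|/k\le4/m$.

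(ii) By (i), $\sigma_1$ and $-\sigma_2$ both equal $2k/\sqrt{k^2+m^2}+o(1)$. The main term increases with $k$ and equals $\frac12$ at $k/m=1/\sqrt{15}\in(0.25,0.27)$.

(iii) We have $\sigma_1(k_m)\to\frac12$. Each $\sA_l$ is compact with norm at most $2$, so the spectrum of $\sH_0$ is discrete away from the integers. Apart from $m$ and $m+1$, only the sectors $l=m-1$ and $l=m+2$ could contribute to $\omega_*$, with $\sigma\to\frac32$ and $\sigma\to-\frac32$ respectively. In both cases $\eta<k<l$, so the left side of \eqref{disp} lies in $(0,l)$. In the first case the right side exceeds $l$. In the second case, $\kappa_l\le l+k$ by \eqref{kappa}, so the right side is at most $m\big(-\frac43+\frac79\cdot1.27+o(1)\big)<0$.
\end{proof}

Let $f_1\in E_{k,m}$ and $f_2\in E_{k,m+1}$ be the eigenvectors \eqref{mode} for $\sigma_1$ and $\sigma_2$, divided by their norms. Put $c_m(k):=(\sC f_1,f_2)$.

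\begin{lem}\label{lem:c}{\bf (Coupling coefficient)}
As $m\to\infty$, $c_m(k)\to\frac{165}{128}$ uniformly for $|k-k_m|\le1$.
\end{lem}

\begin{proof}
Let $|l-m|\le2$ and $\eta=j_m+o(m^{1/3})$, and substitute $r=1-tm^{-2/3}$. By \eqref{airy}, $(m/2)^{1/3}J_l(\eta r)$ converges locally uniformly in $t\geq0$ to $\Ai(\mathrm a+2^{1/3}t)$. By Lommel's integral,
\[
\int_0^1J_l(\eta r)^2\,r\,dr=\tfrac12\Big(J_l'(\eta)^2+\big(1-l^2/\eta^2\big)J_l(\eta)^2\Big)=2^{1/3}m^{-4/3}\big(\Ai'(\mathrm a)^2+o(1)\big).
\]
Since $\int_{\mathrm a}^\infty\Ai^2=\Ai'(\mathrm a)^2$, the rescaled $L^2$ norms converge to the norm of the limit. So the convergence is strong in $L^2$, and the limit is the same for all these $l$ and $\eta$.

It follows that the squared norm in $B$ of each of the two vectors \eqref{mode} is of exact order $m^{2/3}$. By \eqref{ext}, the squared exterior norm is $o(m^{1/3})$. Let $\zeta_m$ be the function $\one_BJ_m(j_mr)$ normalized in $L^2(\R^2)$. The measures $\zeta_m^2\,dX$ concentrate on $\pa B$. As $\sigma_1\to\frac12$ and $\sigma_2\to-\frac12$, we obtain in $L^2(\R^2)$, in the components $(+,-,3)$,
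\begin{align*}
f_1&=\tfrac18\zeta_m\,e^{im\theta}\big(5e^{i\theta},\ 3e^{-i\theta},\ i\sqrt{30}\big)+o(1),\\
f_2&=\tfrac18\zeta_m\,e^{i(m+1)\theta}\big(-3e^{i\theta},\ -5e^{-i\theta},\ i\sqrt{30}\big)+o(1).
\end{align*}
By \eqref{cin} and \eqref{cout}, $c_m\to\frac1{64}\big(30+\frac{15}2+\frac{15}2+\frac{75}2\big)=\frac{165}{128}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eig}]
Set $\nu_1:=m+\sigma_1$, $\nu_2:=m+1+\sigma_2$ and
\[
\omega_m:=\tfrac12(\nu_1+\nu_2),\qquad d_m:=\tfrac12(\nu_1-\nu_2),\qquad \gamma_m:=|\sigma_1\sigma_2|^{1/2}|c_m| .
\]
These functions have the stated properties by Lemmata \ref{lem:coll} and \ref{lem:c}. From now on $m$ and $N$ are fixed, and constants may depend on them.

By Lemmata \ref{lem:coll}(iii) and \ref{lem:kelvin}(i), there is a circle $\Gamma$ around $\omega_*$ with the following property. For all $k$ near $k_m$, it stays at a distance bounded below from the spectrum of $\sH_0$, and it encloses only $\nu_1$ and $\nu_2$. Give the domain $\mathcal Y$ of $\sM$ its graph norm. By \eqref{DT}, \eqref{H} and \eqref{Gexp}, $\sH$ has domain $\mathcal Y$ and
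\begin{equation}\label{Hexp}
\sH-\sH_0=-\e\sA(\sC+\sC^*)+O(\e^{3/2})\qquad\text{as operators }\mathcal Y\to E_k .
\end{equation}
On $\Gamma$ the resolvent of $\sH_0$ is uniformly bounded from $E_k$ to $\mathcal Y$. By a Neumann series, the projector
\[
P:=\frac1{2\pi i}\oint_\Gamma(\omega-\sH)^{-1}d\omega
\]
is well defined, and $P-P_0=O(\e)$ from $E_k$ to $\mathcal Y$. Here $P_0$ is the orthogonal projector onto the span of $f_1,f_2$. Hence $P$ has rank two and $Pf_1,Pf_2$ is a basis of its range \cite[I-\S4.6]{Kato}.

From $P_0(P-P_0)P_0=-P_0(P-P_0)^2P_0$ we get $(Pf_j,f_l)=\delta_{jl}+O(\e^2)$. By \eqref{Hexp},
\[
(\sH Pf_j,f_l)=\nu_l(Pf_j,f_l)+\big((\sH-\sH_0)Pf_j,f_l\big)=\nu_l\delta_{jl}-\e\sigma_l\big((\sC+\sC^*)f_j,f_l\big)+O(\e^{3/2}).
\]
So in the basis $Pf_1,Pf_2$ the operator $-i\sH$ is represented by
\[
-i\begin{pmatrix}\sigma_1&0\\0&\sigma_2\end{pmatrix}\begin{pmatrix}\nu_1/\sigma_1&-\e\overline{c_m}\\-\e c_m&\nu_2/\sigma_2\end{pmatrix}+O(\e^{3/2}).
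\]
The main term is Hamiltonian, being a skew-adjoint matrix times a self-adjoint one. Since $\sigma_1\sigma_2<0$ and $d_m=O(\e)$, the eigenvalues are
\[
-i\omega_m+O(\e^{3/2})\pm\big(\e^2\gamma_m^2-d_m^2+O(\e^{5/2})\big)^{1/2}.
\]
This implies \eqref{lambda}.
\end{proof}

\section{Block-decoupling and optimality of the growth rate}\label{sec:block}

In this section constants are again independent of $k\geq\e$ and of $m$. Put $w(s):=\sqrt{s(1-s)}$ for $s\in(0,1)$, and $w(s):=0$ otherwise.

\subsection{The resonant blocks}

\begin{lem}\label{lem:res}{\bf (Resonance inequality)}
Let $s\in(0,1)$ and $0<\mu<\frac1{100}$. Let $u$ and $v$ belong to the spectral subspaces of $\sA$ for $[s-\mu,s+\mu]$ and $[s-1-\mu,s-1+\mu]$ respectively. Then
\[
w(s)\,|(\sC u,v)|\le\big(\Lambda+C\mu^{1/4}\big)\|u\|\,\|v\| .
\]
\end{lem}

\begin{proof}
{\bf Reductions.} The operator $\sA$ preserves the sectors and $\sC$ shifts them. By the Cauchy--Schwarz inequality we may assume that $u\in E_{k,m}$ and $v\in E_{k,m+1}$ are unit vectors. If $\min(s,1-s)<2\sqrt\mu$, the claim follows from the boundedness of $\sC$.

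By Lemma \ref{lem:kelvin}(iii), $s\le\frac56k+\mu$ if $m=0$, and $1-s\le\frac56k+\mu$ if $m=-1$. Moving $s$ by $\mu$ changes $w(s)$ by at most $\sqrt\mu$. So we may assume
\begin{equation}\label{red}
\begin{gathered}
\min(s,1-s)\ge\sqrt\mu,\qquad\|(\sA-s)u\|\le2\mu,\qquad\|(\sA-s+1)v\|\le2\mu,\\
s\le\tfrac56k\ \text{ if }m=0,\qquad 1-s\le\tfrac56k\ \text{ if }m=-1 .
\end{gathered}
\end{equation}
Let $a_+,a_-,a_3$ be the squared norms of $u_+,u_-,u_3$ in $L^2(B)$, and $a_o:=\|u\|^2_{\rm out}$. These four numbers add up to $1$. Define $b_+,b_-,b_3,b_o$ in the same way for $v$.
\\[1mm]
{\bf Two quadratic identities.} By \eqref{A}, $2(a_+-a_-)=(\sA u,u)$. Hence
\begin{equation}\label{id1}
a_+=a_-+\tfrac s2+O(\mu).
\end{equation}
Let $q$ be the function associated with $u$ by \eqref{Aq}. Then $\pa_\pm q=(s\mp2\one_B)u_\pm+O(\mu)$ in $L^2(\R^2)$. By Plancherel's theorem $\|\pa_+q\|=\|\pa_-q\|$. Therefore
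\[
(2+s)^2a_--(2-s)^2a_+\le s^2a_o+O(\mu).
\]
We insert \eqref{id1} and divide by $8s$. This gives $a_-\le\frac1{16}(2-s)^2+\frac18a_o+O(\sqrt\mu)$. Using \eqref{id1} again,
\begin{equation}\label{ua}
\tfrac95a_++\tfrac56a_-+a_3=1-a_o+\tfrac25s+\tfrac{19}{30}a_-+O(\mu)\le p(s)-\tfrac{221}{240}a_o+O(\sqrt\mu),
\end{equation}
where $p(s):=1+\frac25s+\frac{19}{480}(2-s)^2$. The same argument applies to $v$, with the signs $\pm$ exchanged and $1-s$ in place of $s$:
\begin{equation}\label{vb}
\tfrac95b_-+\tfrac56b_++b_3\le p(1-s)-\tfrac{221}{240}b_o+O(\sqrt\mu).
\end{equation}
{\bf The interior part.} By \eqref{cin} and $|Z|\le1$,
\begin{align*}
|c_{\rm in}(u,v)|&\le\sqrt{a_3b_3}+\tfrac12\sqrt{a_+b_+}+\tfrac12\sqrt{a_-b_-}+\tfrac32\sqrt{a_+b_-}\\
&\le\tfrac12(a_3+b_3)+\tfrac14\big(\tfrac35a_++\tfrac53b_+\big)+\tfrac14\big(\tfrac53a_-+\tfrac35b_-\big)+\tfrac34(a_++b_-).
\end{align*}
The last line is half the sum of the left sides of \eqref{ua} and \eqref{vb}. Put $\beta:=\frac12(a_o+b_o)\in[0,1]$. Since $p(\frac12)=\frac{165}{128}$, we obtain
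\begin{equation}\label{inb}
|c_{\rm in}(u,v)|\le\tfrac{165}{128}+\tfrac{19}{480}\big(s-\tfrac12\big)^2-\tfrac{221}{240}\beta+O(\sqrt\mu).
\end{equation}
{\bf The exterior part.} Write $w=w(s)\le\frac12$. We claim that
\begin{equation}\label{outb}
w\,|c_{\rm out}(u,v)|\le\tfrac{11}{24}\beta .
\end{equation}
By \eqref{cout}, it suffices to show that $w^2(1+1/\kappa)\le(\frac{11}{12})^2$ for $\kappa:=\min(\kappa_m,\kappa_{m+1})$. If $m\notin\{0,-1\}$, then $\kappa\ge1$ and the left side is at most $\frac12$. If $m=0$, then $\kappa\ge k\geq\frac65s$ by \eqref{kappa} and \eqref{red}. The left side is then at most $(1-s)(s+\frac56)\le(\frac{11}{12})^2$. The case $m=-1$ is the same, with $1-s$ in place of $s$.
\\[1mm]
{\bf Conclusion.} We have $(s-\frac12)^2=\frac14-w^2\le\frac12-w$. Also $\frac{11}{24}-\frac{221}{240}w\le\frac{221}{240}(\frac12-w)\le\frac12-w$. So \eqref{inb} and \eqref{outb} give
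\[
w\,|(\sC u,v)|\le\tfrac{165}{128}\,w+\big(1+\tfrac{19}{960}\big)\big(\tfrac12-w\big)+O(\sqrt\mu)\le\tfrac{165}{256}+O(\sqrt\mu),
\]
because $1+\frac{19}{960}<\frac{165}{128}$.
\end{proof}

\subsection{Removal of the non-resonant blocks and proof of the main result}

For $\alpha\in(0,1)$ define
\[
g(s):=(s^2+\alpha^2)^{-1/2},\qquad F(s):=s\,g(s),\qquad \cN(u):=(g(\sA)u,u).
\]
Then $\frac13\|u\|^2\le\cN(u)\le\alpha^{-1}\|u\|^2$. We also set
\[
\sK:=[F(\sA),\sC],\qquad \sK(t):=e^{it}e^{it\sA}\,\sK\,e^{-it\sA}.
\]

\begin{lem}\label{lem:avg}{\bf (Block-decoupling by averaging)}
For every $\delta>0$ there are $\alpha$ and $T>0$, independent of $k$, such that
\[
\Big|\frac1T\int_0^T(\sK(t)u,u)\,dt\Big|\le\Big(\Lambda+\frac\delta2\Big)\cN(u)\qquad\text{for all }u\in E_k .
\]
\end{lem}

\begin{proof}
We choose $\alpha$ first, then a small $\mu>0$, and finally $T$. Put
\[
u_s:=(2\mu)^{-1/2}\,\one_{[s-\mu,s+\mu]}(\sA)\,u,\qquad \varrho(s):=g(s)\|u_s\|^2 .
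\]
Then $u_s=0$ for $|s|>3$, and $\int\varrho\,ds\le(1+C_\alpha\mu)\cN(u)$. The Fourier transform of $s\mapsto u_s$ is $(2/\mu)^{1/2}\tau^{-1}\sin(\mu\tau)\,e^{-i\tau\sA}u$. Hence, by Plancherel's theorem,
\begin{equation}\label{fejer}
\int_\R(\sK u_s,u_{s-1})\,ds=\int_\R\mathcal F_\mu(\tau)\,(\sK(\tau)u,u)\,d\tau,\qquad\mathcal F_\mu(\tau):=\frac{\sin^2(\mu\tau)}{\pi\mu\tau^2}.
\end{equation}
The Fej\'er kernel $\mathcal F_\mu$ is a probability density.

We estimate the left side of \eqref{fejer}. By spectral localization,
\[
|(\sK u_s,u_{s-1})|\le|F(s)-F(s-1)|\,|(\sC u_s,u_{s-1})|+C_\alpha\mu\,\|u_s\|\|u_{s-1}\| .
\]
As $\alpha\to0$,
\[
\frac{|F(s)-F(s-1)|}{\sqrt{g(s)g(s-1)}}\longrightarrow2w(s)\qquad\text{uniformly for }|s|\le3 .
\]
Indeed $|F|\le1$ and $F\to\sgn$ locally uniformly away from $0$, while $(g(s)g(s-1))^{-1/2}$ tends uniformly to $|s(s-1)|^{1/2}$, which vanishes at $0$ and $1$.

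Let $\delta'>0$. Recall that $g\ge\frac14$ on $[-3,3]$. Taking $\alpha$ small and then $\mu$ small, Lemma \ref{lem:res} gives
\[
|(\sK u_s,u_{s-1})|\le2\big(\Lambda\one_{(0,1)}(s)+\delta'\big)\sqrt{\varrho(s)\varrho(s-1)}\le\big(\Lambda\one_{(0,1)}(s)+\delta'\big)\big(\varrho(s)+\varrho(s-1)\big).
\]
The intervals $(0,1)$ and $(-1,0)$ are disjoint, so the integral of the right side is at most $(\Lambda+2\delta')\int\varrho$. For $\delta'$ and $\mu$ small, the modulus of \eqref{fejer} is therefore at most $(\Lambda+\delta/4)\cN(u)$.

Apply this bound to $e^{-it\sA}u$, which has the same value of $\cN$, and average over $t\in[0,T]$:
\[
\Big|\int_\R\mathcal F_\mu(\tau)\,\frac1T\int_0^T(\sK(t+\tau)u,u)\,dt\,d\tau\Big|\le\Big(\Lambda+\frac\delta4\Big)\cN(u).
\]
Replacing $\sK(t+\tau)$ by $\sK(t)$ changes the left side by at most
\[
2\|\sK\|\,\|u\|^2\int_\R\mathcal F_\mu(\tau)\min(1,|\tau|/T)\,d\tau .
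\]
Since $\|\sK\|\le2\|\sC\|$, this is at most $\frac\delta4\cN(u)$ for large $T$, uniformly in $k$.
\end{proof}

\noindent{\sc Proof of Theorem \ref{thm:main}.}
We may assume $\delta<\Lambda$.

(i) Fix $m$ so large that $\gamma_m(k)^2-(4N/m)^2\ge(\Lambda-\delta/2)^2$ for $|k-k_m|\le1$. For every small $\e$, at least $N$ consecutive positive integers $n$ satisfy $|n\e-k_m|\le N\e$. For each of them $|d_m(n\e)|\le4N\e/m$. By \eqref{lambda},
\[
\re\lambda^+\ge(\Lambda-\delta/2)\e-O(\e^{5/4})\geq(\Lambda-\delta)\e .
\]

(ii) Fix $\alpha$ and $T$ as in Lemma \ref{lem:avg}. Constants may now depend on them, but not on $n$. Let $u(t)$ solve \eqref{evol}, and put $Y(t):=\sT(t)^*u(t)$ and $u_0:=u(0)$. By \eqref{DT}, $\sT^*\sA=\sA\sT^{-1}$. Hence, by \eqref{Gt}, for $0\le t\le T$,
\[
\dot Y=-i\sA\big(\sT^*\sG\sT\big)^{-1}Y=-i\sA Y+i\e\sA\big(e^{it}\sC+e^{-it}\sC^*\big)Y+O(\e^{3/2})Y .
\]
In particular $Y(t)=e^{-it\sA}u_0+O(\e)\|u_0\|$. Since $g(\sA)\sA=F(\sA)$ is self-adjoint,
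\[
\frac d{dt}\cN(Y)=2\e\re\big(ie^{it}\sK Y,Y\big)+O(\e^{3/2})\|u_0\|^2=2\e\re\big(i\sK(t)u_0,u_0\big)+O(\e^{3/2})\|u_0\|^2 .
\]
Lemma \ref{lem:avg} yields
\begin{equation}\label{step}
\cN(Y(T))\le\big(1+(2\Lambda+\delta)\e T+O(\e^{3/2})\big)\cN(u_0).
\end{equation}
We now return from $Y(T)$ to $u(T)$. Write $\sT=\sT(T)$. By \eqref{Gt}, $\sT^*=\sT^{-1}+O(\e^{3/2})$, so \eqref{DT} gives $[\sA,\sT]=O(\e^{3/2})$. The function $g$ is holomorphic near $[-2,2]$, and Cauchy's formula gives $[g(\sA),\sT]=O(\e^{3/2})$. Therefore $\sT g(\sA)\sT^*=g(\sA)+O(\e^{3/2})$, that is, $\cN(Y(T))=(1+O(\e^{3/2}))\cN(u(T))$.

For small $\e$, \eqref{step} thus implies
\[
\cN(u(T))\le e^{2(\Lambda+\delta)\e T}\cN(u(0)).
\]
The evolution of $u$ is a group, so this inequality can be iterated. Finally, $\|u(t)\|\le2\|u_0\|$ on $[0,T]$, and $\cN(\sG v)$ is equivalent to $(\sG v,v)$ uniformly in $\e$ and $n$. This proves (ii). \qed

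\appendix

\section{Expansion of the vortex ring}\label{app}

We prove Lemma \ref{lem:Phi}. The first order expansion of the ring is classical \cite{Fr2}. We need it with derivatives up to the boundary, so we derive it from Definition \ref{def:ring}. The symbol $O_\infty(\e^{3/2})$ denotes a term that is $O(\e^{3/2})$ in every $C^j$ norm. We write $D=D_\e$ and $\ell:=\log(1/\e)$.
\\[1mm]
{\bf Regularity of the boundary.} Let $\sN f:=-\frac1\pi\int\log|X-X'|f(X')\,dX'$. The function $\psi_0:=\sN\one_B$ equals $\frac12(1-r^2)$ in $B$ and $-\log r$ outside. As $s\to0$ one has \cite[Section 2]{FS}
\[
\Theta(s)=\log\frac8{\sqrt s}-2+O\Big(s\log\frac1s\Big),\qquad\Theta'(s)=-\frac1{2s}+O\Big(\log\frac1s\Big).
\]
Inserting this in \eqref{psi} we find, in $C^1(B_3)$,
\begin{equation}\label{psiexp}
\psi=c_1+c_2\big(x+\tfrac\e2x^2\big)+\sN\one_D+\tfrac\e2\big(x\,\sN\one_D+3\,\sN(x\one_D)\big)+O(\e^2\ell),
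\end{equation}
with constants $c_1,c_2$ depending on $\e$. By (a), $\sN\one_D\to\psi_0$ in $C^1(B_3)$. Evaluating \eqref{psiexp} at points of $\pa D$ near $(\pm1,0)$ gives $c_1,c_2\to0$. Hence $\psi\to\psi_0$ in $C^1(B_3)$.

Since $\pa_r\psi_0=-1$ on $\pa B$, the zero set of $\psi$ near $\pa B$ is a graph $r=1+\rho(\theta)$, with $\rho\to0$ in $C^1$. The boundary $\pa D$ lies in this graph and meets every ray from the origin, so the two coincide. In addition,
\begin{equation}\label{pde}
-\Delta\psi+\e h^{-1}\psi_x=2h^2\one_D .
\end{equation}
So $\psi$ is bounded in $C^{1,1/2}(B_2)$, and $\rho$ in $C^{1,1/2}$, uniformly in $\e$.

We use the Schauder estimate for volume potentials \cite{Mir}: for $j\ge1$, if a density is $C^{j-1,1/2}$ on each side of a $C^{j,1/2}$ curve, then its Newtonian potential is $C^{j+1,1/2}$ on each side up to the curve, with the corresponding bound. We apply it to \eqref{pde}, alternately with the implicit function theorem for $\psi=0$. This bounds $\rho$ in every $C^j$, uniformly in $\e$. It also shows that $U$ is continuous and smooth on each side of $\pa D$. As $U$ is harmonic outside the core and constant at infinity, it is bounded and Lipschitz.
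\\[1mm]
{\bf Size of the deformation.} Let $\rho_j$ be the Fourier coefficients of $\rho$. We have
\[
|re^{i\theta}-r'e^{i\theta'}|^2=(r-r')^2+rr'|e^{i\theta}-e^{i\theta'}|^2 .
\]
So, for $|r-1|,|r'-1|\le\|\rho\|_\infty$, the logarithmic kernel differs from its value at $r=r'=1$ by at most a function of $\theta-\theta'$ with integral $O(\|\rho\|_\infty)$. Therefore, on $\pa D$,
\[
\sN\one_D=\psi_0+\sN(\one_D-\one_B)=-\rho(\theta)+\sum_{j\ne0}\frac{\rho_j}{|j|}e^{ij\theta}+O(\|\rho\|_\infty^2).
\]
On $\pa D$, the next term of \eqref{psiexp} is a fixed multiple of $\e\cos\theta$, up to $O(\e\|\rho\|_\infty)$. The term with $c_2$ is $c_2\cos\theta+O(|c_2|(\e+\|\rho\|_\infty))$.

The first harmonic of the equation $\psi|_{\pa D}=0$ now gives $c_2=O(\e+\|\rho\|_\infty)$. The harmonics with $|j|\ge2$ control the corresponding $\rho_j$, since $1-1/|j|\ge\frac12$. The conditions on area and centroid give $\rho_0,\rho_{\pm1}=O(\|\rho\|_\infty^2)$. Altogether
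\[
\|\rho\|_{L^2}\le C\big(\e^2\ell+\|\rho\|_\infty^2\big).
\]
Since $\|\rho\|^2_\infty\le C\|\rho\|_{L^2}\|\rho\|_{H^1}=o(1)\|\rho\|_{L^2}$, we get $\|\rho\|_{L^2}=O(\e^2\ell)$. Interpolation with the uniform $C^j$ bounds gives $\rho=O_\infty(\e^{3/2})$.
\\[1mm]
{\bf First order in $\e$.} Map $\overline B$ onto $\overline D$ by a diffeomorphism $\mathrm{id}+O_\infty(\e^{3/2})$. By Schauder estimates for \eqref{pde} with zero Dirichlet data, the pull-back of $\psi$ is $\psi_0+\e\psi_1+O_\infty(\e^{3/2})$. Here $-\Delta\psi_1=5x$ in $B$ and $\psi_1=0$ on $\pa B$, that is, $\psi_1=\frac58x(1-r^2)$.

The field \eqref{Phi1} is tangent to $\pa B$ and satisfies
\[
\Phi_1\cdot\nabla\psi_0+\psi_1=0,\qquad\dv\Phi_1+x=0 .
\]
We compose with its flow at time $\e$. Then $\psi$ becomes $\psi_0+O_\infty(\e^{3/2})$ and still vanishes on $\pa B$. The measure $h\,dX$ becomes $(1+O_\infty(\e^{3/2}))\,dX$.
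\\[1mm]
{\bf Exact straightening.} We make four more changes of variables in $\overline B$, each of the form $\mathrm{id}+O_\infty(\e^{3/2})$.

The first moves the critical point of $\psi$ to the origin. By Taylor's formula, $\psi=\psi(0)-\frac12X\cdot Q(X)X$ with a symmetric matrix $Q=I+O_\infty(\e^{3/2})$. The second is $X\mapsto(2\psi(0))^{-1/2}Q(X)^{1/2}X$, after which $\psi$ is radial.

Write the measure as $(1+f)\,dX$. Then $\int_Bf=0$, because $\int_Dh=\pi$. Let $f_0$ be the mean of $f$ on circles, and put
\[
f_1(r,\theta):=\frac1{2\pi}\int_0^{2\pi}t\,(f-f_0)(r,\theta+t)\,dt .
\]
Both $f_0$ and $f_1$ are smooth on $\overline B$, and $\pa_\theta f_1=f-f_0$. The third change, $\theta\mapsto\theta+f_1/(1+f_0)$, turns the measure into $(1+f_0)\,dX$. The fourth,
\[
X\mapsto\Big(2\int_0^1\big(1+f_0(tX)\big)t\,dt\Big)^{1/2}X,
\]
turns it into $dX$. These two keep $\psi$ radial.

We have obtained $\Phi=\mathrm{id}+\e\Phi_1+O_\infty(\e^{3/2})$ on $\overline B$. The contraction of $U$ with $h\,dx\wedge dy$ is $d\psi$. Hence in the new coordinates $U=\Omega\,\pa_\theta$, with $\Omega=-\psi'(r)/r=1+O_\infty(\e^{3/2})$. The field $\curl U=2\pa_z$ is unchanged. Finally, we extend $\Phi-\mathrm{id}$ and $\Phi_1$ by a fixed bounded linear extension operator from $C^1(\overline B)$ to $C^1$ fields supported in $B_2$. \qed

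\end{document}
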